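\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\re}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\Sgn}{Sgn}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\title{Finite time stopping and its failure for the wave equation
with dry friction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the wave equation with dry (Coulomb) friction in a bounded
open set. A conjecture of H.~Brezis from the early seventies predicts
that its solutions come to rest in finite time.

In dimension one we prove the conjecture for all strong solutions.
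More precisely, a solution of finite energy stops if and only if its
initial slope and velocity are bounded, and we give a sharp bound for
the stopping time.

In higher dimension we disprove it. In every bounded open set there is
a smooth, compactly supported displacement which, released from rest,
never stops.

\medskip
\noindent\textbf{Mathematics Subject Classification 2020:}
35L86, 35B40, 35L05, 74M10.
\end{abstract}

\section{Introduction}

Let $\Omega$ be a nonempty bounded open subset of $\re^{d}$. Let $\Sgn$
be the multivalued sign, namely $\Sgn(v)=\{v/|v|\}$ for $v\neq 0$ and
$\Sgn(0)=[-1,1]$. We study the equation
\begin{equation}
 u_{tt}-\Delta u+\Sgn(u_{t})\ni 0
 \qquad\mbox{in }(0,+\infty)\times\Omega,
 \label{eqn}
\end{equation}
with the boundary and initial conditions
\begin{equation}
 u=0\ \mbox{ on }\partial\Omega,\qquad u(0)=u_{0},\qquad u_{t}(0)=u_{1}.
 \label{data}
\end{equation}

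It describes a string ($d=1$) or a membrane ($d=2$) subject to dry
friction. The wave speed and the friction coefficient have been
normalized by scaling. The equilibria are the functions
$u\in H^{1}_{0}(\Omega)$ with $|\Delta u|\leq 1$.

The scalar model $x''+x+\Sgn(x')\ni 0$ loses a fixed amount of
amplitude at each swing, and hence it stops after finitely many swings.
For (\ref{eqn})--(\ref{data}), well-posedness follows from the theory
of maximal monotone operators~\cite{Br}, and convergence to an
equilibrium was proved by Haraux~\cite{H79}. As reported
in~\cite{BCD}, Brezis conjectured in the early seventies that the
equilibrium is reached in finite time.

Cabannes~\cite{Ca1,Ca2} confirmed this for the string with special
classes of initial data. Later work turned to finite systems of
oscillators, including discretized strings (see~\cite{BC,DM,AAC}).
Baji, Cabot and D\'{\i}az~\cite{BCD} returned to the partial
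differential equation, with an additional viscous term. They compared
finite time and exponential convergence under suitable further
assumptions, and they recorded the case of a string with arbitrary data
as open. We know of no later solution, in any dimension.

The difficulty comes from the places where the limit equilibrium has
$|\Delta u|$ equal or close to~$1$. Where $\Delta u=1$, the elastic
force cancels the friction acting on positive velocities, and
arbitrarily weak waves travel with no loss. We call such a region
\emph{critical}.

In this paper we settle the conjecture. The answer depends on the
dimension.
\begin{itemize}
 \item For $d=1$, a solution stops if and only if $u_{0}'$ and $u_{1}$
 are bounded (Theorem~\ref{thm:string}). In particular, all strong
 solutions stop. No assumption is made on the limit equilibrium.

 \item For $d\geq 2$, the conjecture fails in every $\Omega$, even with
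 $u_{0}\in C^{\infty}_{c}(\Omega)$ and $u_{1}=0$
 (Theorem~\ref{thm:membrane}).
\end{itemize}

The counterexample follows the strategy that Ghisi, Gobbino and
Haraux~\cite[Section~5]{GGH} devised for linear equations with strong
damping. They first produce the desired behavior at one prescribed
time, by means of an arbitrarily small force acting on a prescribed
group of Fourier components. Then they add countably many such forces,
acting on orthogonal subspaces. Here the small force is a perturbation
of $\Delta u_{0}$. It creates a long winding critical channel, whose
parts are set in motion one after the other.

Equation (\ref{eqn}) has no superposition principle, and we need a
substitute for orthogonality. We prove that a small motion never
crosses an annulus where $|\Delta u_{0}|$ stays away from~$1$
(Proposition~\ref{prop:wall}). The proof is a local energy argument in
the spirit of~\cite{ADS}, closed by De Giorgi's iteration. Energy
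estimates alone are exactly borderline in two space variables. We gain
the missing power from Strichartz's inequality on short time intervals,
a device known from~\cite{BaCh}.

The positive result uses different tools. We work with the Riemann
invariants, whose maximum principle under monotone damping appears
in~\cite{H09}. We concentrate the friction on a grid, as in the
well-balanced schemes of~\cite{GT,AAD}. The new step is a counting
argument along two paths, traced backward in time from a moving point.

Section~\ref{sec:results} contains the statements, and
Section~\ref{sec:string} the proofs for the string. The confinement
result is proved in Section~\ref{sec:wall}, and the counterexamples are
built in Section~\ref{sec:counter}.

\section{The results}\label{sec:results}

A solution of (\ref{eqn})--(\ref{data}) is a function
$$u\in C^{0}([0,+\infty),H^{1}_{0}(\Omega))\cap
C^{1}([0,+\infty),L^{2}(\Omega))$$
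which takes the initial data and satisfies $u_{tt}-\Delta u+\sigma=0$
in the sense of distributions, for some measurable $\sigma$ with
$\sigma\in\Sgn(u_{t})$ almost everywhere. The first order form of the
equation is governed by the sum of a skew-adjoint operator and the
subdifferential of a continuous convex function. Hence, by~\cite{Br},
there is exactly one solution for each
$(u_{0},u_{1})\in H^{1}_{0}(\Omega)\times L^{2}(\Omega)$. Moreover,
$\|z_{t}\|_{2}^{2}+\|\nabla z\|_{2}^{2}$ is nonincreasing when $z$ is
the difference of two solutions. Here and below $\|\cdot\|_{p}$ is the
$L^{p}$ norm in the space variables.

The \emph{stopping time} of $u$ is
$$T_{*}:=\inf\{T\geq 0: u_{t}(t)=0\mbox{ for every }t\geq T\}
\in[0,+\infty].$$

\begin{thm}[The string]\label{thm:string}
Let $\Omega=(0,L)$, let
$(u_{0},u_{1})\in H^{1}_{0}(\Omega)\times L^{2}(\Omega)$, and set
$$\Theta:=\esssup_{(0,L)}\,(u_{0}'+|u_{1}|)-
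\essinf_{(0,L)}\,(u_{0}'-|u_{1}|).$$
The solution of (\ref{eqn})--(\ref{data}) behaves as follows.
\begin{enumerate}
 \item[(1)] \emph{(Bounded slope and velocity)} If $\Theta<+\infty$,
 then
 \begin{equation}
  \frac{\Theta-L}{2}\leq T_{*}\leq\Theta+\frac{1}{2}\min\{\Theta,L\}.
  \label{th:time}
 \end{equation}
 \item[(2)] \emph{(Unbounded slope or velocity)} If $\Theta=+\infty$,
 then $T_{*}=+\infty$.
\end{enumerate}
\end{thm}

The main point is the upper bound in (\ref{th:time}), while the other
assertions are elementary. Statement~(1) covers all strong solutions,
namely those with $u_{0}\in H^{2}\cap H^{1}_{0}$ and
$u_{1}\in H^{1}_{0}$.

\begin{rmk}
The upper bound is sharp. Take $u_{0}=0$ and $u_{1}\equiv A>L/2$, so
that $\Theta=2A$. The solution is symmetric about $L/2$, and for
$x\leq L/2$ it is given by
$$u(t,x)=\begin{cases}
At-t^{2}/2 & \mbox{if }t\leq x,\\
Ax-x^{2}/2 & \mbox{if }x\leq t\leq L-x,\\
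x(L-x)/2+(A-L/2)(L-t) & \mbox{if }L-x\leq t\leq L+x.
\end{cases}$$
Thus $T_{*}\geq 3L/2$, which is the limit of the right-hand side of
(\ref{th:time}) as $A\downarrow L/2$.
\end{rmk}

In higher dimension, smoothness of the data does not force a solution
to stop.

\begin{thm}[Counterexamples]\label{thm:membrane}
Let $d\geq 2$, let $\Omega\subseteq\re^{d}$ be a bounded open set, and
let $\mathcal{B}\subseteq\Omega$ be an open ball. There is an
equilibrium $u_{*}\in C^{\infty}_{c}(\mathcal{B})$ such that, for every
integer $m\geq 0$ and every $\eta>0$, one can find
$u_{0}\in C^{\infty}_{c}(\mathcal{B})$ with the following properties.
\begin{enumerate}
 \item[(1)] \emph{(Smallness)} We have
 $\|u_{0}-u_{*}\|_{C^{m}}\leq\eta$.
 \item[(2)] \emph{(Localization)} The solution of
 (\ref{eqn})--(\ref{data}) with $u_{1}=0$ is supported in $\mathcal{B}$
 at all times.
 \item[(3)] \emph{(Endless motion)} This solution has $T_{*}=+\infty$.
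\end{enumerate}
\end{thm}

\begin{rmk}
A solution which is constant on some time interval is at an
equilibrium, and remains there. Therefore the solution above moves
during every time interval. Its initial datum is specially designed,
and we do not decide whether generic smooth data stop when $d\geq 2$.
\end{rmk}

\section{Proofs in dimension one}\label{sec:string}

\subsection{Notation}

We extend $u$ and $\sigma$ to odd $2L$-periodic functions of $x$, and
we set $P:=u_{x}+u_{t}$ and $Q:=u_{x}-u_{t}$. Then $Q(t,x)=P(t,-x)$ and
\begin{equation}
 P_{t}-P_{x}=-\sigma,\qquad Q_{t}+Q_{x}=\sigma,\qquad
 \sigma\in\Sgn(P-Q).
 \label{riemann}
\end{equation}
The number $\Theta$ is the essential oscillation of $P(0,\cdot)$ on
$\re$.

Let $h:=L/N$, where $N$ is a positive integer. A \emph{node} is a point
$z=(t,x)=(nh,jh)$ with $n\geq 1$, $j\in\mathbb{Z}$, and $n+j$ even. Let
$\pi$ be the projection of $\re$ onto $[-1,1]$. Given numbers $p_{z}$,
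$q_{z}$ on the first row $t=h$, we define them at all nodes by
\begin{equation}
 s_{z}:=\pi\Big(\frac{p_{z}-q_{z}}{h}\Big),\qquad
 p_{z+(h,-h)}:=p_{z}-hs_{z},\qquad
 q_{z+(h,h)}:=q_{z}+hs_{z}.
 \label{scheme}
\end{equation}

We draw time upward and attach these values to the edges of the
lattice. The node $z$ has two incoming edges, which carry $p_{z}$ from
the lower right and $q_{z}$ from the lower left. It has two outgoing
edges, which carry $p_{z}-hs_{z}$ to the upper left and $q_{z}+hs_{z}$
to the upper right. Both outgoing values lie between $p_{z}$ and
$q_{z}$.

\subsection{A basic lemma}

\begin{lemma}\label{lemma:paths}
Assume that the values on the first row are $2L$-periodic in $x$,
satisfy $p_{(h,x)}=q_{(h,-x)}$, and lie in an interval of length
$\Theta+2h$. If $|p_{z_{0}}-q_{z_{0}}|>6h$ at a node
$z_{0}=(t_{0},x_{0})$, then
$$t_{0}\leq\Theta+\frac{1}{2}\min\{\Theta,L\}.$$
\end{lemma}

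\begin{proof}
The recursion preserves periodicity and symmetry. Hence $p_{z}=q_{z}$
whenever $x\in L\mathbb{Z}$, and we can assume that $0<x_{0}<L$. Let
$M$ and $m$ be the larger and the smaller of $p_{z_{0}}$ and
$q_{z_{0}}$. We call a node \emph{fast} if $|p_{z}-q_{z}|\geq 2h$, and
\emph{slow} otherwise.

\medskip\noindent\textit{Two backward paths.}
The \emph{upper path} leaves $z_{0}$ downward along the edge with value
$M$. Suppose that it reaches a node $z$ along an edge with value
$\alpha$. Let $b$ be the value on the incoming edge of $z$ which
continues this edge in a straight line, and let $c$ be the value on the
other incoming edge. By (\ref{scheme}),
$$\alpha=b-h\,\pi\Big(\frac{b-c}{h}\Big).$$
We continue the path according to the following rule.
\begin{itemize}
 \item If $b>c+h$, it goes straight on. The new value is $b=\alpha+h$.
 \item If $b\leq c+h$, it turns. Here $\alpha=\min\{c,b+h\}$, so the
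 new value $c$ is at least $\alpha$. It is at least $\alpha+h$ if $z$
 is fast.
\end{itemize}
The path ends with an incoming edge of a node $(h,X)$ of the first row.
It turns whenever $x\in L\mathbb{Z}$, so it stays in $0\leq x\leq L$.

The value never decreases along the path, and it gains at least $h$ at
each fast node after $z_{0}$. A turn leaves the path in the same
vertical strip of width $h$. Going straight moves it to an adjacent
strip, with a gain of $h$. Consequently every node $z=(t,x)$ of the
upper path satisfies
\begin{equation}
 \max\{p_{z},q_{z}\}\geq M+|x-x_{0}|-h.
 \label{upper}
\end{equation}

The \emph{lower path} is the upper path of the solution
$(-p_{z},-q_{z})$. We denote its last node by $(h,X')$. Its nodes
$z'=(t',x')$ satisfy
\begin{equation}
 \min\{p_{z'},q_{z'}\}\leq m-|x'-x_{0}|+h.
 \label{lower}
\end{equation}

Let $k$ and $k'$ be the numbers of fast nodes, other than $z_{0}$, on
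the two paths. Comparing their final values, we find
$M-m+h(k+k')\leq\Theta+2h$. From (\ref{upper}) and (\ref{lower}) at the
last nodes we find $M-m+|X-X'|\leq\Theta+4h$. Since $M-m>6h$, we obtain
\begin{equation}
 h(k+k')\leq\Theta-4h,\qquad |X-X'|\leq\min\{\Theta,L\}.
 \label{budget}
\end{equation}

\medskip\noindent\textit{A characteristic cannot join two slow nodes.}
Let $z$ and $z'$ be slow nodes of the upper and of the lower path,
respectively. By (\ref{upper}) and (\ref{lower}), both $p_{z}-p_{z'}$
and $q_{z}-q_{z'}$ are at least
$$M-m-6h+|x-x_{0}|+|x'-x_{0}|>|x-x'|.$$
On the other hand, (\ref{scheme}) gives $|p_{z}-p_{z'}|\leq|x-x'|$ if
$t+x=t'+x'$, and $|q_{z}-q_{z'}|\leq|x-x'|$ if $t-x=t'-x'$. Hence $z$
and $z'$ do not lie on a common characteristic line.

\medskip\noindent\textit{Counting.}
At each step of a path, one of $t+x$ and $t-x$ decreases by $2h$ and
the other is unchanged. Thus at each node after $z_{0}$ the path enters
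exactly one new characteristic line. Both paths enter all the lattice
lines $t+x=\lambda$ with
$$h+\max\{X,X'\}\leq\lambda<t_{0}+x_{0},$$
and all the lattice lines $t-x=\lambda$ with
$$h-\min\{X,X'\}\leq\lambda<t_{0}-x_{0}.$$
There are $(2t_{0}-2h-|X-X'|)/(2h)$ such lines. On each of them at
least one of the two entry nodes is fast. Since a given path enters
different lines at different nodes,
$$t_{0}-h-\frac{|X-X'|}{2}\leq h(k+k').$$
The conclusion follows from (\ref{budget}).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:string}}

\paragraph{\textmd{\textit{Lower bound}}}
Suppose that $T_{*}<+\infty$. Then $u(T_{*})$ is an equilibrium, so
$P(T_{*},\cdot)=u_{x}(T_{*},\cdot)$ is even, $2L$-periodic and
$1$-Lipschitz. Its oscillation is at most $L$. By (\ref{riemann}) we
have $|P(0,x+T_{*})-P(T_{*},x)|\leq T_{*}$ almost everywhere. Therefore
$\Theta\leq L+2T_{*}$. This proves statement~(2) and the lower bound in
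(\ref{th:time}).

\paragraph{\textmd{\textit{Comparison with the discrete solution}}}
Let $\Theta<+\infty$. For each node $z=(t,x)$ consider the square
$$R_{z}:=\{(t',x'):|t'-t|+|x'-x|<h\},$$
of area $2h^{2}$. Let $S_{z}$ and $A_{z}$ be the means of $\sigma$ and
$u_{t}$ on $R_{z}$. Let $P_{z}$ be the mean of $P$ on the lower right
side of $R_{z}$, and let $Q_{z}$ be the mean of $Q$ on its lower left
side. These traces make sense because, by (\ref{riemann}), each of $P$
and $Q$ is $1$-Lipschitz in time along almost every characteristic of
its own family. Integrating (\ref{riemann}) over $R_{z}$ gives
$$P_{z+(h,-h)}=P_{z}-hS_{z},\qquad Q_{z+(h,h)}=Q_{z}+hS_{z},$$
while the Lipschitz property gives
\begin{equation}
 |P_{z}-Q_{z}-2A_{z}|\leq 2h.
 \label{mean}
\end{equation}

Let $(p_{z},q_{z})$ be the solution of (\ref{scheme}) that agrees with
$(P_{z},Q_{z})$ on the first row. It satisfies the assumptions of
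Lemma~\ref{lemma:paths}. Set
$$a_{z}:=P_{z}-p_{z},\qquad b_{z}:=Q_{z}-q_{z},$$
$$2V_{z}:=P_{z}-Q_{z}-hS_{z},\qquad 2v_{z}:=p_{z}-q_{z}-hs_{z}.$$
Expanding the squares, we find
$$a_{z+(h,-h)}^{2}+b_{z+(h,h)}^{2}-a_{z}^{2}-b_{z}^{2}
=-4h(S_{z}-s_{z})(V_{z}-v_{z}).$$
The definition of $s_{z}$ implies that $s_{z}v_{z}=|v_{z}|$. Since also
$\sigma u_{t}=|u_{t}|$, we have
$$-(S_{z}-s_{z})(V_{z}-v_{z})\leq|V_{z}|-S_{z}V_{z}
\leq\frac{1}{h^{2}}\iint_{R_{z}}|u_{t}-V_{z}|.$$

Fix $T>0$ and sum over the nodes with $0\leq x<2L$. For $nh\leq T$ we
obtain
\begin{equation}
 h\sum_{t=nh}(a_{z}^{2}+b_{z}^{2})\leq
 4\sum_{t\leq T}\iint_{R_{z}}|u_{t}-V_{z}|.
 \label{error}
\end{equation}
The step function equal to $A_{z}$ on $R_{z}$ converges to $u_{t}$ in
$L^{2}$ on bounded sets as $N\to+\infty$. By (\ref{mean}) we have
$|V_{z}-A_{z}|\leq 2h$, so the right-hand side of (\ref{error}) tends
to~$0$.

At the nodes with $t>\Theta+\frac12\min\{\Theta,L\}$,
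Lemma~\ref{lemma:paths} and (\ref{mean}) give
$$2|A_{z}|\leq|a_{z}|+|b_{z}|+8h.$$
Letting $N\to+\infty$, we conclude that $u_{t}=0$ for these
times.\qed

\section{Confinement of small motions}\label{sec:wall}

\subsection{Notation}\label{sec:notation}

From now on $d\geq 2$. For $x=(x_{1},x')\in\re\times\re^{d-1}$ we set
$y:=(x_{1},|x'|)\in\re^{2}$. On functions of $y$, the Laplacian of
$\re^{d}$ becomes
$$\LL w:=\rho^{-1}\operatorname{div}(\rho\nabla w)
=\Delta w+\frac{d-2}{y_{2}}\,\partial_{2}w,
\qquad\rho(y):=y_{2}^{d-2},$$
where the derivatives refer to $y$.

Let $B$ be an open disc whose closure lies in $\{y_{2}>0\}$, and let
$\widetilde{B}:=\{x\in\re^{d}:y\in B\}$. Given $g\in L^{\infty}(B)$, we
consider the problem
\begin{equation}
 w_{tt}-\LL w+\sigma=g,\qquad \sigma\in\Sgn(w_{t}),\qquad
 w|_{\partial B}=0,\qquad w(0)=w_{t}(0)=0.
 \label{eqn:w}
\end{equation}
Its unique solution is $w=u-u_{0}$, where $u$ solves
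(\ref{eqn})--(\ref{data}) in $\widetilde{B}$ with $\Delta u_{0}=g$ and
$u_{1}=0$. Indeed, by uniqueness this function depends only on $t$
and~$y$.

For every Lipschitz weight $\varphi(t,y)$, the energy identity of the
linear wave equation reads
\begin{equation}
 \int_{B}\rho\,\varphi(t)e(t)
 +\int_{0}^{t}\!\!\int_{B}\rho\,\varphi\,(|w_{t}|-gw_{t})
 =\int_{0}^{t}\!\!\int_{B}\rho\,
 (\varphi_{t}e-w_{t}\nabla w\cdot\nabla\varphi),
 \label{energy}
\end{equation}
where $e:=(w_{t}^{2}+|\nabla w|^{2})/2$. We also need the estimate
\begin{equation}
 \int_{B}\rho\,|\nabla w_{t}(t)|^{2}\leq
 \beta^{2}:=\int_{B}\rho\,[(|g|-1)^{+}]^{2}
 \qquad\forall t\geq 0.
 \label{energy2}
\end{equation}
To prove it, take $\varphi=1$ in (\ref{energy}). This yields
$2\int_{B}\rho\,e(s)\leq\beta^{2}s^{2}$. The energy of $w(t+s)-w(t)$ is
nonincreasing in $t$, so it obeys the same bound. We divide by $s^{2}$
and let $s\to 0$.

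\subsection{A dispersive lemma}

We use Strichartz's inequality~\cite{St} in two space variables, namely
\begin{equation}
 \big\|e^{\pm it|\nabla|}f\big\|_{L^{6}(\re\times\re^{2})}
 \leq C\big\||\nabla|^{1/2}f\big\|_{2},
 \qquad |\nabla|:=\sqrt{-\Delta}.
 \label{strichartz}
\end{equation}

\begin{lemma}\label{lemma:disp}
Let $J$ be a closed interval of length $1$, and let
$Z\in C^{0}(J,H^{1}(\re^{2}))\cap C^{1}(J,L^{2}(\re^{2}))$ solve
$$Z_{tt}-\Delta Z=H_{1}+H_{2},$$
with $H_{1},H_{2}\in L^{2}(J\times\re^{2})$ and $|H_{1}|\leq 4$. Assume
that $\|\nabla Z_{t}(t)\|_{2}\leq\Lambda$ in $J$, with $\Lambda\geq 1$,
and define $\ell\geq 0$ by
\begin{equation}
 \ell^{2}:=\sup_{J}\big(\|Z_{t}\|_{2}^{2}+\|\nabla Z\|_{2}^{2}\big)
 +\|H_{2}\|_{L^{2}(J\times\re^{2})}^{2}
 +\|Z_{t}\|_{L^{1}(J\times\re^{2})}.
 \label{defn:ell}
\end{equation}
Then $\|Z_{t}\|_{L^{2}(J\times\re^{2})}^{2}\leq
C\Lambda\,\ell^{\,2+1/70}$, where $C$ is an absolute constant.
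\end{lemma}

\begin{proof}
Only the case $0<\ell<1$ needs a proof. Set $k:=\ell^{-36/35}$ and
$n:=\lceil k^{2/3}\rceil$. Let $\phi\geq 0$ be smooth, supported in the
unit disc, with integral~$1$. Set $\phi_{k}(y):=k^{2}\phi(ky)$,
$\Phi:=\phi_{k}*\phi_{k}$, and $Y(t):=\Phi*Z_{t}(t)$. Then
\begin{equation}
 \|Y(t)\|_{2}\leq\ell,\qquad
 \|Z_{t}(t)-Y(t)\|_{2}\leq 2\Lambda/k=2\Lambda\,\ell^{\,1+1/35}.
 \label{mollify}
\end{equation}

We divide $J$ into $n$ equal intervals. On one of them, say $I$ with
left endpoint $t_{0}$, Duhamel's formula gives $Y=Y_{1}+Y_{2}$, where
\begin{align*}
 Y_{1}(t)&:=\int_{t_{0}}^{t}
 \big[\cos((t-s)|\nabla|)\Phi\big]*H_{1}(s)\,ds,\\
 Y_{2}(t)&:=\Phi*\Big[\cos((t-t_{0})|\nabla|)Z_{t}(t_{0})
 -\sin((t-t_{0})|\nabla|)\,|\nabla|Z(t_{0})\Big]\\
 &\qquad+\int_{t_{0}}^{t}\Phi*\cos((t-s)|\nabla|)H_{2}(s)\,ds.
\end{align*}

For $s\geq 0$, the function $\cos(s|\nabla|)\Phi$ is supported in the
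disc of radius $s+2/k$, and its $L^{2}$ norm is at most $Ck$. Its
$L^{1}$ norm is therefore at most $C(1+ks)$, and hence
$$\|Y_{1}(t)\|_{\infty}\leq C(n^{-1}+kn^{-2})\leq Ck^{-1/3}.$$

As for $Y_{2}$, we combine (\ref{strichartz}) with the inequalities
$\|\phi_{k}*f\|_{\infty}\leq Ck^{1/3}\|f\|_{6}$ and
$\||\nabla|^{1/2}(\phi_{k}*f)\|_{2}\leq Ck^{1/2}\|f\|_{2}$. Using
Minkowski's inequality for the integral term, we get
$\|Y_{2}\|_{L^{6}(I,L^{\infty})}\leq Ck^{5/6}\ell$. We apply
H\"older's inequality in $I$ and sum over the $n$ intervals. This gives
$$\int_{J}\|Y(t)\|_{\infty}\,dt\leq
C\big(k^{-1/3}+n^{1/6}k^{5/6}\ell\big)\leq
C\big(k^{-1/3}+k^{17/18}\ell\big)\leq C\ell^{\,1/35}.$$

Thus the set of times where $\|Y(t)\|_{\infty}>\ell^{\,1/70}$ has
measure at most $C\ell^{\,1/70}$. At those times we bound
$\int Z_{t}Y\,dy$ by $\ell^{2}$. At the other times we bound it by
$\ell^{\,1/70}\|Z_{t}(t)\|_{1}$. Together with (\ref{mollify}), this
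yields
\[
\iint Z_{t}^{2}=\iint Z_{t}Y+\iint Z_{t}(Z_{t}-Y)
\leq C\ell^{\,2+1/70}+2\Lambda\,\ell^{\,2+1/35}.\qedhere
\]
\end{proof}

\subsection{An impenetrable annulus}

Let $K\subseteq B$ be a closed annulus of width $6b$. Let $K_{r}$ be
the set of points of $K$ whose distance from $\partial K$ is greater
than $r$.

\begin{prop}\label{prop:wall}
For every $\ep\in(0,1)$ there is $\eta_{0}=\eta_{0}(d,B,K,\ep)>0$ with
the following property. Suppose that $|g|\leq 1-\ep$ in $K$, and that
the solution of (\ref{eqn:w}) satisfies
\begin{equation}
 \sup_{t\geq 0}\big(\|w(t)\|_{H^{1}(B)}+\|w_{t}(t)\|_{H^{1}(B)}\big)
 \leq 1,\qquad
 \int_{0}^{+\infty}\!\!\int_{K}|w_{t}|\leq\eta_{0}.
 \label{hp:wall}
\end{equation}
Then $w=0$ in $[0,+\infty)\times K_{2b}$.
\end{prop}

\begin{proof}
We take $\eta_{0}\leq 1$, extend $w$ by $0$ for $t<0$, and set
$v:=w_{t}$. Since the initial data vanish, $w_{tt}-\LL w=F$ in
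$\re\times B$, where $|F|\leq 2$ in $\re\times K$. We write $\iint_{U}$
for the integral over $\re\times U$, and we set
$$D(r):=\iint_{K_{r}}|v|.$$

Let $b\leq r<r+4\delta\leq 2b$. We abbreviate $D:=D(r)$ and
$U_{i}:=K_{r+i\delta}$. For $i=1,\ldots,4$, let
$\chi_{i}\in C^{\infty}_{c}(U_{i-1})$ take values in $[0,1]$ and be
equal to $1$ in $U_{i}$, with derivatives of order $j$ bounded by
$C_{j}\delta^{-j}$. The notation $X\lesssim X'$ means
$X\leq C\delta^{-A}X'$, where $A>0$ is an absolute constant and $C$
depends only on $d$, $B$, $K$, $\ep$. Our goal is the inequality
\begin{equation}
 D(r+4\delta)\lesssim D(r)^{1+1/280}.
 \label{goal}
\end{equation}

We fix $\theta\in C^{\infty}_{c}((0,1))$, nonnegative and with
integral~$1$. Convolving in time, we split $w$ into the slow part
$\bar{w}:=\theta*w$ and the fast part $z:=w-\bar{w}$. We also set
$\bar{v}:=\theta*v=\theta'*w$, so that $v=\bar{v}+z_{t}$.

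\medskip\noindent\textit{The slow part.}
We have
$$\LL\bar{w}=\theta'*v-\theta*F,\qquad
\LL\bar{v}=\theta''*v-\theta'*F.$$
By (\ref{hp:wall}), the right-hand sides are bounded in $L^{4}(K)$
uniformly in time. Interior $W^{2,4}$ estimates and Morrey's embedding
show that $\bar{w}(t)$ and $\bar{v}(t)$ are uniformly bounded in
$C^{1,1/2}(K_{b})$. Their norms in $L^{1}(U_{0})$ are at most $CD$,
because $\|w(t)\|_{L^{1}(U_{0})}\leq D$. We apply the planar
interpolation inequality
$$\|f\|_{C^{1}}\leq C\|f\|_{1}^{1/7}\|f\|_{C^{1,1/2}}^{6/7}$$
to $\chi_{1}\bar{w}(t)$ and $\chi_{1}\bar{v}(t)$. Since
$\iint_{U_{1}}|\bar{v}|\leq D$, we obtain
\begin{equation}
 \sup_{\re\times U_{1}}\big(|\nabla\bar{w}|+|\bar{v}|\big)
 \lesssim D^{1/7},\qquad
 \iint_{U_{1}}\bar{v}^{2}\lesssim D^{8/7}.
 \label{slow}
\end{equation}

\medskip\noindent\textit{Energy of the fast part.}
Nash's inequality $\|f\|_{2}^{2}\leq C\|f\|_{1}\|\nabla f\|_{2}$,
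applied to $\chi_{1}v(t)$, gives $\iint_{U_{1}}v^{2}\lesssim D$. Since
$|z(t)|\leq\int_{t-1}^{t}|v(s)|\,ds$ and $z_{t}=v-\theta*v$, it follows
that
$$\iint_{U_{1}}\big(|z|+|z_{t}|+z^{2}+z_{t}^{2}\big)\lesssim D.$$
Moreover $z_{tt}-\LL z=H:=F-\theta*F$, with $|H|\leq 4$ in
$\re\times K$. We multiply this equation by $\rho\chi_{2}^{2}z$ and
integrate up to a time $T$. The boundary term tends to $0$ along a
sequence $T\to+\infty$, because $zz_{t}$ is integrable in
$\re\times U_{1}$. By Young's inequality we obtain
\begin{equation}
 \iint_{U_{2}}|\nabla z|^{2}\lesssim
 \iint_{U_{1}}\big(z_{t}^{2}+z^{2}+|z|\big)\lesssim D.
 \label{fast}
\end{equation}

\medskip\noindent\textit{Gain of a power.}
The function $Z:=\chi_{3}z$ solves $Z_{tt}-\Delta Z=H_{1}+H_{2}$ in
$\re\times\re^{2}$, with
$$H_{1}:=\chi_{3}H,\qquad
H_{2}:=\frac{d-2}{y_{2}}\chi_{3}\partial_{2}z
-2\nabla\chi_{3}\cdot\nabla z-z\Delta\chi_{3}.$$
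Its energy $E:=\|Z_{t}\|_{2}^{2}+\|\nabla Z\|_{2}^{2}$ satisfies
$|E'|\leq 8\|Z_{t}\|_{1}+\|H_{2}\|_{2}^{2}+E$. By the previous step,
$$\int_{\re}\big(E+|E'|+\|H_{2}\|_{2}^{2}+\|Z_{t}\|_{1}\big)\,dt
\lesssim D.$$
Let $\ell_{j}$ be defined by (\ref{defn:ell}) with $J=[j,j+1]$. Since
$\sup_{J}E\leq\int_{J}(E+|E'|)$, we have
$\sum_{j}\ell_{j}^{2}\lesssim D$. Also
$\|\nabla Z_{t}(t)\|_{2}\lesssim 1$ by (\ref{hp:wall}). Hence
Lemma~\ref{lemma:disp} gives
$$\iint_{U_{3}}z_{t}^{2}\lesssim\sum_{j}\ell_{j}^{\,2+1/70}
\leq\Big(\sum_{j}\ell_{j}^{2}\Big)^{1+1/140}\lesssim D^{1+1/140}.$$
Recalling (\ref{slow}) and that $D\leq 1$, we deduce
\begin{equation}
 \iint_{U_{3}}v^{2}\lesssim D^{1+1/140}.
 \label{gain}
\end{equation}

\medskip\noindent\textit{Conclusion.}
In $K$ we have $|v|-gv\geq\ep|v|$. We use (\ref{energy}) with
$\varphi=\chi_{4}$, and then (\ref{slow}), (\ref{fast}) and
(\ref{gain}). We find
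$$\iint_{U_{4}}|v|\lesssim
\iint_{U_{3}}|v|\big(|\nabla\bar{w}|+|\nabla z|\big)
\lesssim D^{8/7}+D^{1/2+1/280}D^{1/2},$$
which proves (\ref{goal}).

Now set $D_{j}:=D(2b-2^{-j}b)$ and $\gamma:=1/280$. By (\ref{goal}),
$D_{j+1}\leq C2^{Aj}D_{j}^{1+\gamma}$. If
$C\eta_{0}^{\gamma}\leq 2^{-A/\gamma}$, induction gives
$D_{j}\leq\eta_{0}2^{-Aj/\gamma}$. Therefore $D(2b)=0$, and $w$ keeps
its initial value $0$ in $K_{2b}$.
\end{proof}

\section{Counterexamples}\label{sec:counter}

As in~\cite{GGH}, the construction has two steps.
\begin{itemize}
 \item Given a disc and a time $T$, we find an arbitrarily small
 perturbation of the critical load $g=1$ whose effect stays in the disc
 and lasts beyond $T$.
 \item We repeat this in countably many disjoint discs, with times
 tending to infinity, and add the resulting motions.
\end{itemize}

\subsection{Motion after a prescribed time}

\begin{prop}\label{prop:one}
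Let $B$ be a disc as in Section~\ref{sec:notation}, let $m\geq 0$ be an
integer, and let $T>0$ and $\kappa>0$. There is
$f\in C^{\infty}_{c}(B)$, with $\|f\|_{C^{m}}\leq\kappa$, such that the
solution of (\ref{eqn:w}) with $g=1+f$ has the following properties.
\begin{enumerate}
 \item[(1)] For every $t\geq 0$ we have
 $\|w(t)\|_{H^{1}(B)}+\|w_{t}(t)\|_{H^{1}(B)}\leq\kappa$.
 \item[(2)] All functions $w(t)$ vanish outside a fixed compact subset
 of $B$.
 \item[(3)] We have $w_{t}(t)\neq 0$ for some $t>T$.
\end{enumerate}
\end{prop}

\begin{proof}
\textit{The channel.}
Fix a closed annulus $K\subseteq B$. In the open disc enclosed by $K$,
choose a smooth embedded compact arc $\Gamma$ of length $2T+4$, for
example a piece of a spiral. Let $s\in[0,2T+4]$ be its arc length.
Using a tubular neighborhood of a slightly longer arc, we find
$\tau\in C^{\infty}_{c}(B)$ such that
$$\tau=\frac{s}{2}-1\quad\mbox{and}\quad|\nabla\tau|=\frac{1}{2}
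\qquad\mbox{on }\Gamma.$$
In particular, $\tau$ equals $-1$ and $T+1$ at the two endpoints.

The compact set $W:=K\cup\{|\nabla\tau|\geq 1\}$ does not meet
$\Gamma$. Let $G$ be a connected open neighborhood of $\Gamma$ with
closure in $B\setminus W$. We choose two functions:
\begin{itemize}
 \item $\mu\in C^{\infty}_{c}(B)$, with values in $[0,1]$, equal to $1$
 in $W$ and to $0$ in $G$;
 \item $\psi\in C^{\infty}_{c}(G\cap\{\tau<0\})$, nonnegative and not
 identically $0$.
\end{itemize}
We fix $\ep\in(0,1)$ with $\ep\|\mu\|_{C^{m}}\leq\kappa/2$. We claim
that
$$f:=-\ep\mu+a\psi$$
has the required properties for every sufficiently small $a>0$.

\medskip\noindent\textit{Smallness and confinement.}
Write the solution as $w=aU_{a}$, and set $V_{a}:=\partial_{t}U_{a}$.
In this proof, constants are independent of $a$. Identity
(\ref{energy}) with $\varphi=1$ becomes
$$\frac{1}{2}\int_{B}\rho\big(V_{a}^{2}+|\nabla U_{a}|^{2}\big)(t)
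+\frac{1}{a}\int_{0}^{t}\!\!\int_{B}\rho
\big[\ep\mu V_{a}^{+}+(2-\ep\mu)V_{a}^{-}\big]
=\int_{B}\rho\,\psi\,U_{a}(t),$$
where $V_{a}^{\pm}\geq 0$ are the positive and negative parts of
$V_{a}$. Moreover $(|g|-1)^{+}=a\psi$. Hence Poincar\'e's inequality
and (\ref{energy2}) give
\begin{equation}
 \sup_{t\geq 0}\big(\|U_{a}(t)\|_{H^{1}}+\|V_{a}(t)\|_{H^{1}}\big)
 \leq C,\qquad
 \int_{0}^{+\infty}\!\!\int_{B}\big(\mu|V_{a}|+V_{a}^{-}\big)\leq Ca.
 \label{bounds}
\end{equation}

For small $a$, this proves (1) and also (\ref{hp:wall}). Since
$g=1-\ep$ in $K$, Proposition~\ref{prop:wall} shows that $w=0$ in
$K_{2b}$ at all times. Outside the middle circle of $K$ we have
$0\leq g\leq 1$. Replacing $(w,\sigma)$ by $(0,g)$ there, we obtain
again a solution of (\ref{eqn:w}). By uniqueness it coincides with $w$,
which proves~(2).

\medskip\noindent\textit{The far end of the channel is reached late.}
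Suppose that (3) fails along a sequence $a\to 0$, so that $V_{a}(t)=0$
for $t\geq T$. The functions
\begin{equation}
 \widehat{U}_{a}:=\int_{0}^{+\infty}e^{-t}U_{a}(t)\,dt
 =\int_{0}^{T}e^{-t}V_{a}(t)\,dt
 \label{laplace}
\end{equation}
are bounded in $H^{1}_{0}(B)$. Up to a subsequence, they converge
weakly to some $\widehat{U}$. By (\ref{bounds}) we have
$\widehat{U}\geq 0$.

We now apply (\ref{energy}) with $\varphi(t,y):=(\tau(y)-t)^{+}$. The
second term on the left is nonnegative, because $|g|\leq 1$ where
$\varphi>0$. The integrand on the right is nonpositive where
$|\nabla\tau|\leq 1$, and in particular outside $W$. Therefore
$$\int_{B}\rho\,\varphi(t)V_{a}(t)^{2}\leq
C\int_{0}^{T}\!\!\int_{W}|V_{a}|\,|\nabla U_{a}|\leq
C\|V_{a}\|_{L^{2}((0,T)\times W)}\qquad\forall t\in[0,T].$$
By (\ref{bounds}), in $(0,T)\times W$ the functions $V_{a}$ are bounded
in $L^{4}$ and tend to $0$ in $L^{1}$. Hence the right-hand side tends
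to $0$. From (\ref{laplace}) we conclude that
\begin{equation}
 \widehat{U}=0\quad\mbox{in the nonempty open set }
 G\cap\{\tau>T+1/2\}.
 \label{vanish}
\end{equation}

\medskip\noindent\textit{The far end must move.}
In $G$ we have $\mu=0$, so that
$$\partial_{t}^{2}U_{a}-\LL U_{a}=\psi+\frac{1-\sigma}{a}\geq\psi.$$
We integrate against $e^{-t}$ and pass to the limit. We obtain
$$\widehat{U}-\LL\widehat{U}\geq\psi\geq 0\qquad\mbox{weakly in }G.$$
A nonnegative $H^{1}$ supersolution in a connected open set vanishes
identically if it vanishes in a ball. This is the strong maximum
principle~\cite[Theorem~8.19]{GiTr}. By (\ref{vanish}) we get
$\widehat{U}=0$ in $G$, and then $\psi=0$. This contradiction
proves~(3).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:membrane}}

\paragraph{\textmd{\textit{A critical equilibrium}}}
After a translation, $\mathcal{B}=\{|x|<4R\}$. Choose a radial function
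$g_{*}\in C^{\infty}_{c}(\{|x|<2R\})$ such that
$$|g_{*}|\leq 1,\qquad g_{*}(x)=1\ \mbox{ for }|x|\leq R,\qquad
\int_{\re^{d}}g_{*}=0.$$
This is possible because the shell $R<|x|<2R$ has larger volume than
the ball $|x|<R$. Let $\mathcal{N}$ be the fundamental solution of
$\Delta$ in $\re^{d}$. By Newton's theorem, $u_{*}:=\mathcal{N}*g_{*}$
vanishes for $|x|\geq 2R$. Thus $u_{*}$ is an equilibrium in
$C^{\infty}_{c}(\mathcal{B})$.

\paragraph{\textmd{\textit{The initial datum}}}
Let $B_{n}$, $n\geq 1$, be pairwise disjoint discs contained in a fixed
compact subset of $\{y_{2}>0,\ |y|<R\}$, and let $\kappa>0$. We apply
Proposition~\ref{prop:one} in $B_{n}$, with $m+n$, $n$, $2^{-n}\kappa$
in place of $m$, $T$, $\kappa$. Let $f_{n}$, $w_{n}$, $\sigma_{n}$ be
the resulting functions. We regard them as functions of $x$, and we
extend $f_{n}$ and $w_{n}$ by $0$ outside $\widetilde{B}_{n}$.

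The series $f:=\sum_{n}f_{n}$ converges with all its derivatives, and
its support stays away from the axis $x'=0$. Hence
$f\in C^{\infty}_{c}(\{|x|<R\})$, with $\|f\|_{C^{m}}\leq C\kappa$. Fix
$\zeta\in C^{\infty}_{c}(\mathcal{B})$ equal to $1$ for $|x|\leq 3R$,
and define
$$u_{0}:=u_{*}+\zeta\cdot(\mathcal{N}*f).$$
Statement~(1) holds when $\kappa$ is small. We have
$\Delta u_{0}=g_{*}+f$ for $|x|\leq 3R$, and
$|\Delta u_{0}|\leq C\kappa$ elsewhere. For small $\kappa$ it follows
that
\begin{equation}
 \Delta u_{0}=1+f_{n}\ \mbox{ in }\widetilde{B}_{n},\qquad
 |\Delta u_{0}|\leq 1\ \mbox{ in }
 \Omega\setminus\bigcup_{n}\widetilde{B}_{n}.
 \label{load}
\end{equation}

\paragraph{\textmd{\textit{Conclusion}}}
Set
$$u(t):=u_{0}+\sum_{n=1}^{\infty}w_{n}(t).$$
By statement~(1) of Proposition~\ref{prop:one}, the series converges in
the energy space, uniformly in time. By statement~(2), each $w_{n}$
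vanishes near $\partial\widetilde{B}_{n}$. Therefore it solves
$$\partial_{t}^{2}w_{n}-\Delta w_{n}
=(1+f_{n}-\sigma_{n})\mathbf{1}_{\widetilde{B}_{n}}$$
in the whole of $(0,+\infty)\times\Omega$.

Let $\sigma:=\sigma_{n}$ in $\widetilde{B}_{n}$, and
$\sigma:=\Delta u_{0}$ elsewhere. From (\ref{load}) we obtain
$u_{tt}-\Delta u+\sigma=0$ and $\sigma\in\Sgn(u_{t})$. Thus $u$ is the
solution with data $(u_{0},0)$, and it is supported in $\mathcal{B}$.
For every $n$, its velocity in $\widetilde{B}_{n}$ is
$\partial_{t}w_{n}$, which is nonzero at some time greater than $n$.
Hence $T_{*}=+\infty$.\qed

\begin{thebibliography}{99}

\bibitem{AAC} \textsc{S.~Adly, H.~Attouch, A.~Cabot}; Finite time
stabilization of nonlinear oscillators subject to dry friction.
\emph{Nonsmooth Mechanics and Analysis}, 289--304, Springer, New York,
2006.

\bibitem{AAD} \textsc{D.~Amadori, F.~Aqel, E.~Dal Santo}; Decay of
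approximate solutions for the damped semilinear wave equation on a
bounded 1d domain. \emph{J.\ Math.\ Pures Appl.}\ \textbf{132} (2019),
166--206.

\bibitem{ADS} \textsc{S.~N.~Antontsev, J.~I.~D\'{\i}az, S.~Shmarev};
\emph{Energy Methods for Free Boundary Problems}. Birkh\"auser, Boston,
2002.

\bibitem{BaCh} \textsc{H.~Bahouri, J.-Y.~Chemin}; \'Equations d'ondes
quasilin\'eaires et estimations de Strichartz. \emph{Amer.\ J.\ Math.}\
\textbf{121} (1999), 1337--1377.

\bibitem{BCD} \textsc{B.~Baji, A.~Cabot, J.~I.~D\'{\i}az}; Asymptotics
for some nonlinear damped wave equation: finite time convergence versus
exponential decay results. \emph{Ann.\ Inst.\ H.~Poincar\'e Anal.\ Non
Lin\'eaire} \textbf{24} (2007), 1009--1028.

\bibitem{BC} \textsc{A.~Bamberger, H.~Cabannes}; Mouvements d'une corde
vibrante soumise \`a un frottement solide. \emph{C.~R.\ Acad.\ Sci.\
Paris} \textbf{292} (1981), 699--702.

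\bibitem{Br} \textsc{H.~Brezis}; \emph{Op\'erateurs maximaux monotones
et semi-groupes de contractions dans les espaces de Hilbert}.
North-Holland, Amsterdam, 1973.

\bibitem{Ca1} \textsc{H.~Cabannes}; Mouvement d'une corde vibrante
soumise \`a un frottement solide. \emph{C.~R.\ Acad.\ Sci.\ Paris}
\textbf{287} (1978), 671--673.

\bibitem{Ca2} \textsc{H.~Cabannes}; Study of motions of a vibrating
string subject to solid friction. \emph{Math.\ Methods Appl.\ Sci.}\
\textbf{3} (1981), 287--300.

\bibitem{DM} \textsc{J.~I.~D\'{\i}az, V.~Millot}; Coulomb friction and
oscillation: stabilization in finite time for a system of damped
oscillators. \emph{XVIII CEDYA}, Tarragona, 2003.

\bibitem{GGH} \textsc{M.~Ghisi, M.~Gobbino, A.~Haraux}; Local and
global smoothing effects for some linear hyperbolic equations with a
strong dissipation. \emph{Trans.\ Amer.\ Math.\ Soc.}\ \textbf{368}
(2016), 2039--2079.

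\bibitem{GiTr} \textsc{D.~Gilbarg, N.~S.~Trudinger}; \emph{Elliptic
Partial Differential Equations of Second Order}. Second edition,
Springer, Berlin, 1983.

\bibitem{GT} \textsc{L.~Gosse, G.~Toscani}; An asymptotic-preserving
well-balanced scheme for the hyperbolic heat equations. \emph{C.~R.\
Math.\ Acad.\ Sci.\ Paris} \textbf{334} (2002), 337--342.

\bibitem{H79} \textsc{A.~Haraux}; Comportement \`a l'infini pour
certains syst\`emes dissipatifs non lin\'eaires. \emph{Proc.\ Roy.\
Soc.\ Edinburgh Sect.~A} \textbf{84} (1979), 213--234.

\bibitem{H09} \textsc{A.~Haraux}; $L^{p}$ estimates of solutions to
some non-linear wave equations in one space dimension. \emph{Int.\ J.\
Math.\ Model.\ Numer.\ Optim.}\ \textbf{1} (2009), no.~1--2.

\bibitem{St} \textsc{R.~S.~Strichartz}; Restrictions of Fourier
transforms to quadratic surfaces and decay of solutions of wave
equations. \emph{Duke Math.\ J.}\ \textbf{44} (1977), 705--714.

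\end{thebibliography}
\end{document}
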